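# Black Holes with a Single Rotational Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stationary, asymptotically flat solutions of the vacuum Einstein equations in dimension $D\ge5$ whose horizons are thin tubes around orbits of a circle of rotations. Finite symmetry groups reduce their existence to the vanishing of a vector in a small fixed subspace. In five dimensions we obtain systems of black rings with the symmetry of any regular polygon or regular solid. Using cyclic symmetry we obtain, in every dimension $D\ge5$, black holes with a connected, non-degenerate horizon $S^1\times S^{D-3}$. The Killing fields of each solution are spanned by the time translation and one rotation. This proves a conjecture of Reall, and shows that the rigidity theorem for higher-dimensional black holes is sharp.

## 1. Introduction

Since the discovery of the black ring [10], much work has gone into classifying stationary vacuum black holes in dimension $D\ge5$. The basic constraint is the rigidity theorem [14, 19]: an analytic, asymptotically flat solution with a non-degenerate rotating horizon has at least one rotational Killing field. The explicit solutions have more. Those of Myers and Perry [21] have $\lfloor (D-1)/2\rfloor$ commuting rotations, the black ring has two, and the five-dimensional uniqueness theorem [15] assumes two. Reall [22] conjectured that the extra symmetry is not forced, and that for $D>4$ there are stationary, asymptotically flat vacuum black holes with only two commuting Killing fields.

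There is evidence of three kinds. Emparan, Harmark, Niarchos and Obers [8] found helical black rings at leading order in the blackfold approximation. At that order the balance of forces fixes the length of the helix but not its shape, so it does not decide which helices, if any, correspond to solutions. Dias et al. [6] found numerically stationary linear perturbations of Myers–Perry metrics which break all but one rotation. Katona and Lucietti [17] constructed exact black holes with one rotation in five-dimensional supergravity, but these carry a Maxwell field. As far as we know, no vacuum example has been established in any dimension.

In this paper we prove the conjecture for every $D\ge5$. We first find five-dimensional solutions with black rings along the Hopf circles over the vertices of a regular polygon or solid (Theorem 1). Our main result is the existence, in every dimension $D\ge5$, of solutions with a connected horizon and exactly two independent Killing fields (Theorem 2).

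The approach to Theorem 1 comes from the work of Hitchin, Manton and Murray on symmetric monopoles [13]. They impose a finite group of rotations with so few invariants that the field equations can be decided in the fixed subspace. We apply this device to the force on a thin black ring. The group of a regular solid leaves one component of this force. For a helical ring several components remain, but we can arrange that at each end of the space of shapes the strands gather in a regular polygon, much as the solitons do at the ends of the cyclic fixed loci in [13]. The mutual attraction of the strands then fixes the sign of the force, and a zero must lie between the ends.

Several other ingredients are borrowed. The helical ansatz is from [8], and the leading balance condition from [9]. That the stationary equations are elliptic up to a Killing horizon is used in [1]. Solving modulo obstructions in the Bianchi gauge is the method of [5]. Small black holes have recently been glued into static spacetimes with positive cosmological constant in [2, 18].

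In Section 2 we review black strings, and in Section 3 we determine their decaying deformations. In Section 4 we introduce two families of symmetric curves and bend a black string along them. In Section 5 we solve the Einstein equations up to a finite-dimensional obstruction, which is evaluated in Section 6. Section 7 determines the Killing fields. Sections 8 and 9 contain the existence theorems.

Our conventions are those of [4]. Thus $\delta=-\mathrm{div}$, $\delta^*$ is the symmetrized covariant derivative, and $\beta h=\delta h+\frac12d\,\mathrm{tr}\,h$. The linearized Ricci tensor is $\mathrm{Ric}'=\frac12\Delta_L-\delta^*\beta$. Constants $C$ do not depend on the thickness $\varepsilon$ of the ring, or on its position within a given family.

## 2. Black holes and black strings

Put $D=n+4$ with $n\ge1$, and let $E=\mathbf R^{n+3}$. On $\mathbf R\times E$ let $\eta=-dt^2+|dx|^2$ and $T=\partial_t$. By a *stationary vacuum black hole* we mean a Ricci-flat Lorentzian manifold containing an open set $\mathcal D=\mathbf R\times(E\setminus\text{compact set})$ with the following properties.

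1. $T$ is a Killing field on $\mathcal D$, and $\partial^j(g-\eta)=O(|x|^{3-D-j})$ for all $j$.
2. The level sets of $t$ are Cauchy surfaces of $\mathcal D$, and $\mathcal D$ is the domain of outer communication of the asymptotic region.
3. The boundary of $\mathcal D$ lies in a bifurcate Killing horizon with compact bifurcation surface.

The local model is the black string
$$g_S=-f\,dt'^2+dz^2+f^{-1}dr^2+r^2g_{S^{n+1}},\qquad f=1-(\varepsilon/r)^n. \tag{1}$$
We regard $r$ as the length of a vector $y\in N=\mathbf R^{n+2}$, and write $\eta_S=-dt'^2+dz^2+|dy|^2$. A tensor is *invariant* if it is independent of $t'$ and $z$.

Let $\kappa=n/2\varepsilon$, and substitute $t'=i\tau$ with $\tau$ of period $2\pi/\kappa$. Then (1) becomes the product of a line with the complete Ricci-flat Riemannian Schwarzschild metric $g_X$ on $X=\mathbf R^2\times S^{n+1}$. Near the sphere $r=\varepsilon$, called the bolt, $\zeta=\sqrt f\,e^{i\kappa\tau}$ is an analytic coordinate on $\mathbf R^2$. The functions $\zeta,\bar\zeta$ correspond to the Kruskal coordinates $\zeta_\pm=\sqrt f\,e^{\pm\kappa t'}$.

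The substitution $dt'=i\,d\tau$ turns any real invariant tensor into a complex-valued tensor, independent of $\tau$ and $z$. We call it *regular* if this extends over the bolt. Curvature and covariant derivatives are given by rational formulae in the components and their derivatives, so they commute with the substitution. Integrals are taken over $X$ and divided by the period of $\tau$, so the measure is $dy$ on $r>\varepsilon$.

Let $|h|_j$ denote the scale-invariant $C^{j,1/2}$ norm of $h$ near a point. For $r\ge2\varepsilon$ it is the norm of the components in the frame $dt',dz,dy$ on a ball of radius $r/4$. For $r\le2\varepsilon$ it is measured on $X$ at the scale $\varepsilon$. Let $\mathcal E_2$ and $\mathcal E_0$ be the spaces of regular invariant tensors with the norms
$$\|h\|_2=\sup\,(r/\varepsilon)^{1/2}|h|_2,\qquad \|\sigma\|_0=\sup\,(r/\varepsilon)^{1/2}r^2|\sigma|_0. \tag{2}$$

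For $e\in N$, separation of variables gives a harmonic function $u_e=e\cdot y+O(\varepsilon^nr^{1-n})$ on $X$. Put
$$Z_e=\mathrm{Hess}\,u_e=O(\varepsilon^nr^{-n-1}).$$
Since $X$ is Ricci-flat, $Z_e$ is trace-free and divergence-free, and $\Delta_LZ_e=0$. It is non-zero for $e\ne0$, because $X$ has no parallel vector field. It represents a sideways translation of the string.

The words *even* and *odd* will refer to the isometry $(t',z,y)\mapsto(-t',-z,-y)$. Two-tensors with constant components are even, and $Z_e$ is odd.

## 3. Deformations of the black string

In this Section $\varepsilon=1$. On invariant tensors, $\Delta_L$ and $\nabla^*\nabla$ differ from the Euclidean Laplacian of $N$ by terms of relative order $r^{-n}$. We use two standard facts about such operators [3].

First, they are Fredholm from $\mathcal E_2$ to $\mathcal E_0$. Being formally self-adjoint, they have as range the annihilator of their decaying kernel.

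Second, a solution of size $O(r^\nu)$, with $\nu\notin\mathbf Z$, is a finite sum of homogeneous harmonic terms up to $O(r^{\nu-n})$, with corresponding bounds on derivatives. In particular a solution in $\mathcal E_2$ is $O(r^{-n})$.

The next result is a form of the absence of static perturbations [16, 23]. We give a proof, since we need the precise regularity class and the low harmonics.

**Proposition 1.** *The kernel of $\Delta_L$ on symmetric two-tensors in $\mathcal E_2$ is $\{Z_e:e\in N\}$.*

*Proof:* The $dz^2$ and mixed $dz$ components of an element $h$ of the kernel are a harmonic function and a harmonic one-form on $X$. They decay, so they vanish by Bochner's formula and the maximum principle. The same applies to $\mathrm{tr}\,h$ and $\delta h$. Thus $h$ is a tensor on $X$ with $\mathrm{Ric}'(h)=0$.

We claim that $h=\mathcal L_Yg_X$ for a smooth invariant vector field $Y=O(r\log r)$. The kernel is a finite-dimensional representation of $O(n+2)$ and of $\tau\mapsto-\tau$, so we may treat each type of component separately.

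Suppose that $h$ changes sign with $\tau$. Then $h=2f\,d\tau\cdot\omega$, where $\omega$ is a one-form on the slice $\tau=0$, smooth up to $r=1$. The equation is $d^*(f^{3/2}d\omega)=0$. Pairing with $\omega$ and integrating gives $d\omega=0$, since $f$ vanishes at $r=1$ and the boundary term at infinity is $O(r^{-n})$. So $\omega=dv$, and $Y=v\,\partial_\tau$.

Now suppose that $h$ is unchanged by $\tau\mapsto-\tau$. If it is $r^2b(r)$ times a transverse trace-free harmonic of degree $l$ on the sphere, then [12, 16]
$$r^{-n-1}\partial_r(r^{n+1}f\,\partial_rb)=l(l+n)r^{-2}b,$$
and $b=0$ by the maximum principle.

If $h$ is built from a coclosed one-form $\omega$ on the sphere, a field $\alpha(r)\omega^\sharp$ with $\alpha$ bounded removes the $dr\cdot\omega$ term. This leaves $r^2b(r)\delta^*\omega$. The Codazzi equation gives $(\partial_rb)\,\delta\delta^*\omega=0$. So either $\delta^*\omega=0$ or $b$ is constant, and what is left is again a Lie derivative.

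There remain the tensors built from a scalar harmonic $S$ of degree $l$. A static metric $e^{2U}d\tau^2+e^{-2U/n}\gamma$ is Ricci-flat when
$$\Delta_\gamma U=0,\qquad \mathrm{Ric}(\gamma)=\tfrac{n+1}{n}\,dU^2.$$
For $g_X$ we have $e^{2U}=f$ and $\gamma=d\rho^2+\varphi^2g_{S^{n+1}}$, with $\varphi=rf^{1/2n}$. Using primes for $d/d\rho$, we have $\varphi'>0$, and $\varphi^{n+1}U'$ is a positive constant. Consider a variation
$$\dot U=vS,\qquad \dot\gamma=S\,(a\,d\rho^2+b\,\varphi^2g_{S^{n+1}}). \tag{3}$$
The equation for $U$, and for $l\ge1$ the mixed Ricci equation, become
$$\varphi^{-n-1}(\varphi^{n+1}v')'=l(l+n)\varphi^{-2}v-\tfrac12U'\big((n+1)b'-a'\big), \tag{4}$$
$$b'-a\,\varphi'/\varphi=-c_nU'v,\qquad c_n=2(n+1)/n^2. \tag{5}$$
We shall reach the form (3) using the smooth vector fields $\alpha_1(r)S\,\nabla r+\alpha_2(r)\nabla_{S^{n+1}}S$.

Let $l\ge2$. Choose $\alpha_2$ to remove the trace-free spherical part of $h$, and then $\alpha_1$ to remove the $dr\cdot dS$ part. No integration is involved, so $a,b,v$ are bounded and $O(r^{-n})$. The trace-free spherical Ricci equation is $a=-(n-1)b$. Then (5) and (4) give
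$$\varphi^{n-1}b=c_n\int_\rho^\infty\varphi^{n-1}U'v\,d\rho,$$
$$\varphi^{-n-1}(\varphi^{n+1}v')'=\big(l(l+n)\varphi^{-2}+nc_nU'^2\big)v+n(n-1)U'\frac{\varphi'}{\varphi}\,b.$$
The system for $(v,r\partial_rv,b)$ has a regular singular point at $r=\infty$, with the integer exponents $l$, $-l-n$ and $1-n$. So if $v\not\equiv0$, we may assume that $v>0$ for large $r$.

On the maximal interval $(\rho_0,\infty)$ where $v>0$, we have $b>0$, and so $\varphi^{n+1}v'$ is increasing. It is negative, because $v\to0$. Hence $v$ is decreasing and cannot vanish at $\rho_0$, so the interval reaches the bolt. Near the bolt $v'\le-\mathrm{const}\cdot U'$. Since $U\to-\infty$ there, $v$ is unbounded, a contradiction. Thus $v=a=b=0$.

Let $l\le1$. Choose $\alpha_1=O(r)$ to make $v=0$, and for $l=1$ choose $\alpha_2=O(\log r)$ to remove the $dr\cdot dS$ part. Then $a,b=O(\log r)$, and (4) says $a'=(n+1)b'$.

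For $l=1$, equation (5) makes $a$ a multiple of $\varphi^{n+1}$, so $a=0$ and $b$ is constant. This variation is induced by a multiple of the conformal field $\nabla_{S^{n+1}}S$.

For $l=0$, the Gauss equation $(\varphi'/\varphi)^2-U'^2/n^2=\varphi^{-2}$ linearizes to $\varphi\varphi'b'=a-b$. Hence $(a-b)'=n(a-b)/\varphi\varphi'$. The non-zero solutions grow like $r^n$, so $a=b$ is constant. At the bolt an invariant tensor is isotropic in $\mathbf R^2$, and the $d\tau^2$ component has been removed, so $a=0$. This proves the claim.

Since $h$ is trace-free and divergence-free, $Y$ is harmonic. It is therefore linear in $y$ up to $O(r^{1/4})$. The linear part is a rotation of $N$, because $h$ decays, and we subtract this Killing field. Then $Y$ tends to a constant vector. After subtracting some $\nabla u_e$ and a multiple of $\partial_\tau$ it decays, and so it vanishes. Hence $h=2Z_e$. ∎

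Fix a smooth function $\psi\ge0$, not identically zero, with support in $(1,2)$. Restoring $\varepsilon$, define for $c\in N$
$$\Theta(c)=\varepsilon^{-1}\psi(r/\varepsilon)\,Z_c.$$
By rotational symmetry and analyticity there are constants $I_0,I_1>0$ with
$$\int\langle\Theta(c),Z_e\rangle=I_0\,\varepsilon^{n-1}\,c\cdot e,\qquad\int\langle Z_c,Z_e\rangle=I_1\,\varepsilon^n\,c\cdot e. \tag{6}$$
Let $\mathcal E_2^\perp$ consist of the tensors orthogonal to every $\Theta(c)$. The Fredholm property, Proposition 1 and the maximum principle for one-forms now give:

**Proposition 2.** *On the black string, $(h,c)\mapsto\frac12\Delta_Lh-\Theta(c)$ is an isomorphism $\mathcal E_2^\perp\times N\to\mathcal E_0$. On one-forms, $\nabla^*\nabla:\mathcal E_2\to\mathcal E_0$ is an isomorphism. By scaling, the norms of the inverses do not depend on $\varepsilon$.*

## 4. Symmetric curves and thin rings

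Let $K$ be a linear vector field on $E$ generating a circle of rotations, of period $2\pi$, and let $L(x)=|K(x)|$. The horizon will be generated by $T+K$, so a ring along the orbit of $x$ moves with speed $L$. Fix $0<L_-<(n+1)^{-1/2}<L_+<1$, and put
$$\mu=\varepsilon^{n/(n+1)},\qquad\text{so that}\qquad\varepsilon\ll\mu,\quad(\varepsilon/\mu)^n=\mu,\quad\mu^2\le\varepsilon.$$
This is the distance at which two strings give each other an acceleration of order one. We consider two families of curves $\mathcal C\subset E$.

*Polyhedral curves.* Here $E=\mathbf C^2$ and $K(x)=ix$. Let $V\subset\mathbf P_1=S^2$ be the set of vertices of a regular solid, or of a regular polygon with at least three sides inscribed in a great circle. The curve $\mathcal C$ is the union of the Hopf circles over $V$ in the sphere of radius $L\in[L_-,L_+]$.

*Helical curves.* Here $E$ is $\mathbf C^m$ or $\mathbf C^m\times\mathbf R$, with $m=\lfloor(D-1)/2\rfloor\ge2$. Choose pairwise coprime integers $p_1,\dots,p_m\ge3$, and let $K$ rotate the $j$th factor $\mathbf C_j$ with weight
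$$w_j=\prod_{i\ne j}p_i.$$
The weights are distinct and have no common factor. They are chosen so that the cyclic subgroup $C_{p_j}$ of the circle acts faithfully on $\mathbf C_j$ and trivially on the other factors. The curve $\mathcal C$ is the orbit of a point $x=(R_1,\dots,R_m)$ in
$$\Pi=\Big\{x\in\mathbf R^m:\ R_j\ge\mu\ \text{ for all }j,\quad L_-^2\le\sum w_j^2R_j^2\le L_+^2\Big\}.$$

A *symmetry* of $\mathcal C$ is a linear isometry of $\eta$ which preserves $\mathbf R\times\mathcal C$ and sends $(T,K)$ to $\pm(T,K)$.

Choose a point $x$ on each component of $\mathcal C$, identify $N$ with $K(x)^\perp$, and define
$$\Psi(t,s,y)=\big(t,\ e^{sK}(x+y)\big),\qquad s\in\mathbf R/2\pi\mathbf Z,\quad y\in N.$$
The orbits have speed at least $L_-$ and bounded acceleration. So there are fixed $r_0,s_0>0$ such that, for $|y|\le3r_0$, the map $\Psi$ is a diffeomorphism onto its image on each $s$-interval of length $s_0$, with uniform bounds. In particular each point has a bounded number of preimages. We call the corresponding pieces of $\mathcal C$ its nearby *strands*.

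For a helical curve and $s_0\le|s|\le\pi$, one of the numbers $|e^{iw_js}-1|$ is bounded below, so $|e^{sK}x-x|\ge\mu/C$. In both families, therefore, $\Psi$ is injective on $|y|\le2\theta\mu$ for a fixed $\theta>0$. From now on $r$ denotes the distance to $\mathcal C$, which equals $|y|$ on this tube.

With $L=L(x)$, the coordinates of the frame moving with the ring are
$$t'=\frac{t-L^2s}{\sqrt{1-L^2}},\qquad z=\frac{L(s-t)}{\sqrt{1-L^2}}. \tag{7}$$
Then $T+K=\sqrt{1-L^2}\,\partial_{t'}$, and
$$\Psi^*\eta=-dt^2+|K(x+y)\,ds+dy|^2=\eta_S+O(|y|).$$
Invariance under $T$ and $K$ is the same as invariance in the sense of Section 2.

Let $\mathcal D=\mathbf R\times\{r>\varepsilon\}$. We define $\mathcal E_2$ and $\mathcal E_0$ on $\mathcal D$ by (2), using Cartesian components where $r\ge2\varepsilon$. On $r\le\theta\mu$ these norms are uniformly equivalent to those of the string. The tensor $\Theta(c)$ makes sense for any $K$-invariant normal field $c$ along $\mathcal C$.

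Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $B=\chi(|y|/r_0)(g_S-\eta_S)$, and let $\Psi_*B$ be its push-forward, summed over the preimages. On the tube $r\le\theta\mu$ we can write
$$\eta+\Psi_*B=g_S+k.$$
Here $k$ is the sum of $\Psi^*\eta-\eta_S$ and the contributions of the other strands. It is smooth across $y=0$. Since the other strands are at distance at least $\theta\mu$,
$$|\partial^jk|\le C_j\,\mu^{1-j}\qquad(j\ge0). \tag{8}$$
Our approximate solution is
$$g_0=\begin{cases}g_S+\tilde k,\quad\tilde k=\big(1-\chi(r/2\varepsilon)\big)k,& r\le\theta\mu,\\ \eta+\Psi_*B,& r\ge4\varepsilon.\end{cases}$$
It is invariant under $T$, $K$ and the symmetries of $\mathcal C$. It equals $g_S$ for $r\le2\varepsilon$ and $\eta$ for $r\ge2r_0$.

**Proposition 3.** $\|\mathrm{Ric}(g_0)\|_0\le C\mu$.

*Proof:* For $r\le8\varepsilon$ this follows from (8). Elsewhere $g_0=\eta+\sum B_i$, where the $i$th strand is at distance $r_i\ge r$ and $|B_i|_2\le C(\varepsilon/r_i)^n$.

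Where the cut-off is $1$, both $\eta_S+B_i$ and $\eta$ are Ricci-flat. So $\mathrm{Ric}(\eta+B_i)$ consists of cross terms between $B_i$ and $\eta-\eta_S=O(r_i)$, and is $O(\varepsilon^nr_i^{-n-1})$. The same bound holds where the cut-off varies.

In a cross term between two different $B_i$, one of the strands is at distance at least $\theta\mu$, and contributes a factor $O(\mu)$. Altogether,
$$r^2|\mathrm{Ric}(g_0)|_0\le C(\mu+r)(\varepsilon/r)^n.$$
On the support of the error $r$ is bounded. Hence $r(\varepsilon/r)^{n-1/2}$ is at most $C\varepsilon^{1/2}=C\mu$ if $n=1$, and at most $\varepsilon$ if $n\ge2$. ∎

## 5. Solutions of the Einstein equations

For a regular invariant tensor $h$ put $g=g_0+h$, and
$$\Phi(h)=\mathrm{Ric}(g)+\delta_g^*\beta_{g_0}h.$$
The derivative of $\Phi$ at $0$ is $\frac12\Delta_L$, taken with respect to $g_0$.

**Proposition 4.** *For small $\varepsilon$ there are $h\in\mathcal E_2^\perp$ and $c$ with*
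$$\Phi(h)=\Theta(c),\qquad\|h\|_2+|c|\le C\mu.$$
*They are invariant under the symmetries of $\mathcal C$. For fixed $\varepsilon$, $c$ depends continuously on $\mathcal C$.*

*Proof:* We first show that Proposition 2 holds for $g_0$ on $\mathcal D$, with uniform bounds. Consider the function on $E$
$$v(x)=\int_{\mathcal C}|x-x'|^{-3/2}\,|dx'|+(1+|x|^2)^{-1/4}.$$
Each term is superharmonic, because $\dim E\ge4$, and is the Newton potential of its negative Laplacian. The bound on the number of strands gives
$$v\le Cr^{-1/2},\qquad-\sum\partial_i^2v\ge r^{-5/2}/C.$$
By comparison with $v$ and the Schauder estimates, the Newton potential is uniformly bounded in the norms (2), taken on all of $E\setminus\mathcal C$. Applied to Cartesian components it preserves invariance, and it inverts the operator $\Delta_L$ of $\eta$ on time-independent tensors.

Take cut-off functions $\chi_1,\chi_2,\chi_3$ of the variable $\log(r/\varepsilon)/\log(\mu/\varepsilon)$, with $\chi_i$ falling from $1$ to $0$ on $[i/5,(i+1)/5]$. Their commutators with $\Delta_L$ have norm $O(1/|\log\varepsilon|)$. On the support of $\chi_3$, the operator of $g_0$ differs from that of $g_S$ by $O(\mu)$ in norm. On the support of $1-\chi_1$, it differs from that of $\eta$ by $o(1)$.

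Given $\sigma\in\mathcal E_0$, let $(h_1,c)$ solve the string problem with source $\chi_2\sigma$, and let $h_2$ solve the flat problem with source $(1-\chi_2)\sigma$. Then $h=\chi_3h_1+(1-\chi_1)h_2$ lies in $\mathcal E_2^\perp$, and
$$\|\tfrac12\Delta_Lh-\Theta(c)-\sigma\|_0=o(1)\|\sigma\|_0.$$
A Neumann series gives a uniformly bounded right inverse.

Conversely, for any $h\in\mathcal E_2^\perp$ and any $c$, the two model estimates applied to $\chi_2h$ and $(1-\chi_2)h$ give
$$\|h\|_2+|c|\le C\|\tfrac12\Delta_Lh-\Theta(c)\|_0+o(1)\|h\|_2.$$
This proves injectivity. The argument for one-forms is the same, with no $c$.

The metric $g_0$ and its inverse are bounded in the scale-invariant norms, and $(\varepsilon/r)^{1/2}\le1$. So the non-linear part $\mathcal N$ of $\Phi$ satisfies
$$\|\mathcal N(h)-\mathcal N(h')\|_0\le C\big(\|h\|_2+\|h'\|_2\big)\|h-h'\|_2$$
on a ball of fixed radius. By Proposition 3 and the contraction principle there is a solution of size $O(\mu)$, unique in a ball of fixed radius.

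Uniqueness gives invariance under the symmetries. It also gives continuity. If $\mathcal C_i\to\mathcal C$, the solutions subconverge locally in $C^2$, in the charts $\Psi$ and in $E$. Every limit is a small solution for $\mathcal C$, and so it is the given one. ∎

**Proposition 5.** *If $\varepsilon$ is small and $c=0$, then $g$ extends to a stationary vacuum black hole. Its horizon is generated by $T+K$, and its bifurcation surface has one component $S^1\times S^{n+1}$ for each component of $\mathcal C$.*

*Proof:* On invariant tensors the equation $\Phi(h)=0$ is elliptic, being a small perturbation of an equation of Laplace type on $X$ or on $E$. So $h$ is smooth, with weighted bounds on all derivatives.

Put $\omega=\beta_{g_0}h$, so that $\mathrm{Ric}(g)=-\delta_g^*\omega$. The Bianchi identity gives
$$\nabla_g^*\nabla_g\,\omega-\mathrm{Ric}(g)\,\omega=0.$$
As a map $\mathcal E_2\to\mathcal E_0$, this operator differs by $O(\mu)$ from the operator $\nabla^*\nabla$ of $g_0$, whose inverse is uniformly bounded. Since $\omega\in\mathcal E_2$, it vanishes, and $\mathrm{Ric}(g)=0$.

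For large $|x|$ the equation reads $\sum\partial_i^2h=O(|h||\partial^2h|+|\partial h|^2)$. Starting from $h=O(|x|^{-1/2})$, the Newton potential improves the rate of decay in finitely many steps to that of the fundamental solution, $|x|^{3-D}$. This is property 1.

Near the bolt $g_0=g_S$, so the elliptic system is analytic, and its solution is analytic [20]. Replace $\zeta,\bar\zeta$ by $\zeta_+,\zeta_-$ in the power series of $g$. This gives an analytic, Ricci-flat Lorentzian metric near $\zeta_\pm=0$, invariant under
$$T+K=\kappa\sqrt{1-L^2}\,\big(\zeta_+\partial_{\zeta_+}-\zeta_-\partial_{\zeta_-}\big).$$
The invariance extends it to a region $|\zeta_+\zeta_-|<\mathrm{const}$. It also forces the hypersurfaces $\zeta_\pm=0$ to be null, with $T+K$ as normal. By (7), the identification $s\sim s+2\pi$ is a boost combined with a non-zero translation of $z$, so it acts freely and properly. This is property 3.

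On $r\le\theta\mu$ we have $g=g_S+O(\mu)$ in the static orthonormal frame of $g_S$, and elsewhere $g=\eta+O(\mu)$. Now $\sqrt{1-L^2}\,dt=dt'+L\,dz$, with $L\le L_+<1$. So $t$ is strictly monotonic along a causal curve in $\mathcal D$, the velocity $dx/dt$ is bounded, and $|dr/dt|\le Cf$. The curve cannot reach $r=\varepsilon$ or infinity at a finite value of $t$. Hence the level sets of $t$ are Cauchy surfaces.

At each point of $\mathcal D$ some combination of $T$ and $K$ is timelike. By adding a large multiple of it to the velocity, any compact path in the space of orbits lifts to a future directed timelike curve, and to a past directed one. So every point of $\mathcal D$ communicates with infinity in both directions. A causal curve crosses each hypersurface $\zeta_\pm=0$ in one direction only, so no other point does. This is property 2. ∎

## 6. The force on a ring

With the constants of (6), define
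$$F=-\frac{I_0}{I_1}\,\frac{c}{\varepsilon}\in N.$$
It may be thought of as the force needed to hold the ring in place at $x$.

Consider a sequence of curves in one family, with $\varepsilon\to0$ and with $x$ convergent. For helical curves, suppose that each ratio $R_j/\mu$ has a limit $\rho_j\in[1,\infty]$. Let $J$ be the set of $j$ for which it is finite, and let $\Gamma_J=\prod_{j\in J}C_{p_j}$. Let $\rho\in E$ have components $\rho_j$ for $j\in J$, and zero otherwise. For polyhedral curves take $\Gamma_J$ to be trivial.

**Proposition 6.** *Along such a sequence,*
$$F\longrightarrow\frac{1-(n+1)L^2}{L(1-L^2)}\,\nabla L+\frac{n(n+1)}2\sum_{\gamma\in\Gamma_J,\ \gamma\ne1}\frac{\rho-\gamma\rho}{|\rho-\gamma\rho|^{n+2}}, \tag{9}$$
*where $L$ and $\nabla L$ are evaluated at the limit of $x$.*

*Proof:* We may pass to subsequences. On $r\le\theta\mu$ write $g=g_S+H$, where $H=\tilde k+h$. The equation is
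$$\Theta(c)=\mathrm{Ric}'(H)+\delta^*\beta h+Q. \tag{10}$$
The operators are those of $g_S$, and $Q$ is at least quadratic in $(\tilde k,h)$. By (8) and Proposition 4, $|Q|\le C\mu^2r^{-2}$.

Put $\lambda=\mu^{3/4}\varepsilon^{1/4}$. Then $\varepsilon\ll\lambda\ll\mu$, and on the annulus $\lambda\le r\le2\lambda$,
$$|h|_2\le C\mu(\varepsilon/\lambda)^{1/2}=o(\lambda). \tag{11}$$
We pair (10) with $\hat Z=\chi(r/\lambda)Z_e$. The left side gives $-I_1\varepsilon^nF\cdot e$. We take the terms on the right in reverse order.

*The non-linear term.* Rescale lengths by $\varepsilon$. By (8), $\tilde k/\mu$ subconverges to a tensor $k_\infty$ which is a radial cut-off times a tensor with constant components. It is even. Also $(h,c)/\mu$ subconverges, locally in $C^2$, to a solution of
$$\tfrac12\Delta_Lh_\infty-\Theta(c_\infty)=-\mathrm{Ric}'(k_\infty),\qquad h_\infty\in\mathcal E_2^\perp.$$
By the uniqueness in Proposition 2, $h_\infty$ is even. So $\varepsilon^2\mu^{-2}Q$ converges locally to an even tensor.

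Since $|Z_e|\le C\varepsilon^nr^{-n-1}$, integrating first over spheres gives
$$\varepsilon^{-n}\int\langle Q,\hat Z\rangle=\frac{\mu^2}{\varepsilon}\int_1^\infty q(\xi)\,d\xi,\qquad\xi=r/\varepsilon,\quad|q(\xi)|\le C\xi^{-2}.$$
Here $q\to0$ pointwise, because $Z_e$ is odd. As $\mu^2\le\varepsilon$, the contribution of $Q$ is $o(\varepsilon^n)$.

*The gauge term.* This is $\int\langle\beta h,\delta\hat Z\rangle$. Since $\delta Z_e=0$, the integrand is supported in the annulus, where $|\beta h|=o(1)$ by (11). The contribution is $o(\varepsilon^n)$.

*The linear term.* This is $\int\langle H,W\rangle$, where $W=(\mathrm{Ric}')^*\hat Z$. Since $\Delta_LZ_e=0$ and $\delta Z_e=0$, the tensor $W$ is supported in the annulus. It is odd, and $\int|W|\le C\varepsilon^n/\lambda$.

Let $k_1$ be the linear term in the Taylor expansion of $k$ at $y=0$. By (8) its coefficients are bounded, and by (8) and (11) we have $H=k(0)+k_1+o(\lambda)$ on the annulus. The constant term is even and drops out. Up to $o(\varepsilon^n)$, we may therefore replace $H$ by any regular tensor that agrees with $k_1$ up to $o(\lambda)$ on the annulus. We do this for each component of $k_1$.

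* The components along $dt'dz$, $dt'dy$ and $dz\,dy$ change sign under $t'\mapsto-t'$ or $z\mapsto-z$. These maps preserve $W$, so they contribute nothing.
* The $dy\,dy$ part is $\mathcal L_Y\eta_S$ for a quadratic vector field $Y$ on $N$. Cut $Y$ off near the bolt and use $\mathcal L_Yg_S$. This is annihilated by $\mathrm{Ric}'$, so it contributes nothing.
* For $(e'\cdot y)\,dz^2$, use $\mathrm{Ric}'(u_{e'}dz^2)=-\frac12Z_{e'}$.
* For $(e'\cdot y)\,d\tau^2$, we may add $(e'\cdot y)|dy|^2$ by the second case, and use $\mathrm{Ric}'(u_{e'}g_X)=-\frac{n+1}2Z_{e'}$.

The last two identities are the linearized formulae for a warped product and for a conformal change, with $u_{e'}$ harmonic. Using (6) and $d\tau^2=-dt'^2$, we conclude that
$$F=\nabla P(0)+o(1),\qquad P=\tfrac12\big(k_{zz}-(n+1)k_{t't'}\big). \tag{12}$$

It remains to evaluate $P$. By (7), $\sqrt{1-L^2}\,L\,ds=dz+L\,dt'$. The part of $\Psi^*\eta-\eta_S$ in the $(t',z)$ directions is therefore
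$$\big(L(x+y)^2-L^2\big)\,ds^2=\frac{2\,y\cdot\nabla L}{L(1-L^2)}\,(dz+L\,dt')^2+O(|y|^2).$$
This gives the first term of (9).

Another strand, at distance $r_i$ from $x$, contributes $O((\mu/r_i)^{n+1})$ to $\nabla P$. So only those at distance $O(\mu)$ survive, and they occur only for helical curves. If $|e^{sK}x-x|=O(\mu)$, then $e^{iw_js}\to1$ for all $j\notin J$. The highest common factor of these $w_j$ is $\prod_{j\in J}p_j$, so $e^{sK}$ tends to an element of $\Gamma_J$. Conversely, each $\gamma\ne1$ in $\Gamma_J$ gives exactly one such strand, the image under $\gamma$ of the strand through $x$.

The components of $K(x)$ in $\mathbf C_j$ tend to zero for $j\in J$. After rescaling by $\mu$, these strands therefore become parallel lines through the points $\gamma\rho-\rho$, with the same coordinates $t'$ and $z$. Their contributions to $k/\mu$ converge smoothly near the origin to $r_\gamma^{-n}(dt'^2+dr_\gamma^2)$, where $r_\gamma$ is the distance to the line. Substituting in (12) gives the second term of (9). ∎

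The first term of (9) vanishes when $L^2=1/(n+1)$, which is the balance condition of [9]. For $n=1$ it agrees with the thin limit of the exact ring [10]; see also [11].

## 7. Killing fields

A helical curve may collapse onto a curve with more symmetry as $\varepsilon\to0$. We therefore have to examine the Killing fields at several scales.

**Proposition 7.** *If $\varepsilon$ is small and $c=0$, every Killing field of $(\mathcal D,g)$ is a linear combination of $T$ and $K$.*

*Proof:* Otherwise there is a sequence with $\varepsilon\to0$, with $x$ convergent, and with Killing algebras $\mathfrak g$ of a fixed dimension greater than two. Let $e$ be the outward radial unit vector for a polyhedral curve, and $(1,\dots,1)/\sqrt m$ for a helical one. In both cases the point $x+\lambda e$ is at distance $\lambda$ from $\mathcal C$.

The Killing fields of $g_S$ are spanned by $\partial_{t'}$, $\partial_z$ and the rotations of $N$. Indeed, a Killing field preserves the norm of the curvature, and hence $r$ and $\nabla r$. Since $f$, $1$ and $r^2$ are linearly independent, it then preserves each of $dt'^2$, $dz^2$ and $g_{S^{n+1}}$.

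Consider the elements $Y$ of $\mathfrak g$ on which $dt'$ and $dz$ vanish at the point $x+4\varepsilon e$ of the slice $t=0$. They form a complement to the span of $T$ and $K$. Give it the norm $|Y|/\varepsilon+|\nabla Y|$ at that point. Rescaled by $\varepsilon$, the metrics converge to $g_S$. So this complement subconverges to a space $\mathfrak a\ne0$ of infinitesimal rotations of $N$. We regard these as skew maps of $E$ which annihilate $K(x)$.

Let $Y$ converge in this way to $A\in\mathfrak a$. On the ray $x+\lambda e$, the Cartesian Christoffel symbols are $O((\varepsilon/\lambda)^{1/2}\lambda^{-1})$, and the curvature is $O((\varepsilon/\lambda)^{1/2}\lambda^{-2})$. The second covariant derivative of a Killing field is a contraction of the field with the curvature. So in Cartesian components
$$\Big|\frac{dY}{d\lambda}-(\nabla Y)e\Big|+\lambda\Big|\frac{d(\nabla Y)}{d\lambda}\Big|\le C\Big(\frac\varepsilon\lambda\Big)^{1/2}\Big(\frac{|Y|}\lambda+|\nabla Y|\Big).$$
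Now $\int_{M\varepsilon}^\infty(\varepsilon/\lambda)^{1/2}d\lambda/\lambda=2M^{-1/2}$. Integrating outwards from $\lambda=M\varepsilon$, with $M$ large, shows that $|Y|/\lambda+|\nabla Y|$ stays bounded. It follows that
$$|\nabla Y-A|+|Y/\lambda-Ae|\le CM^{-1/2}+o(1)\qquad(M\varepsilon\le\lambda\le1).$$

Take any sequence of scales $\lambda$ with $\lambda=1$, or with $\varepsilon\ll\lambda\ll1$, and rescale about $x$ by $\lambda$. The metrics converge to $\eta$ away from the limit of the curves, whose complement is connected. Since $M$ was arbitrary, $\mathfrak g$ converges to a space $\mathfrak g_\lambda$ of Killing fields of $\eta$ spanned by $T$, the limit of $K$, and the rotations about $x$ given by the same space $\mathfrak a$.

Every element of $\mathfrak g_\lambda$ takes a value at $x$ in the span of $T$ and $K(x)$. Moreover $\mathfrak g_\lambda$ is preserved by the limit of any symmetries which move $x$ a distance $O(\lambda)$. At the image of $x$ under such a limit $\gamma$, the rotation $A$ is therefore tangent to $\gamma K(x)$.

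First take $\lambda=1$. The symmetries are transitive on $\mathcal C$, so $A$ is tangent to the whole limit curve. Its flow is isometric and fixes $x$, so it fixes the component through $x$ pointwise.

For a polyhedral curve, $A$ is then a rotation of the complex line orthogonal to $x$. If it is non-zero, it fixes only two points of $\mathbf P_1$. Since $V$ has at least three points, $A=0$.

For a helical curve, $A$ vanishes on every $\mathbf C_j$ for which $R_j$ has a positive limit, because the weights are distinct. If $R_j\to0$, take $\lambda=R_j\ge\mu$ and $\gamma\in C_{p_j}$. In the limit $A(\gamma x-x)/R_j$ is both parallel and orthogonal to $K(x)$, so it is zero. The vectors $(\gamma x-x)/R_j$ span $\mathbf C_j$, because $p_j\ge3$. Thus the skew map $A$ vanishes on $\mathbf C^m$, which has codimension at most one in $E$. Again $A=0$.

In both cases $\mathfrak a=0$, a contradiction. ∎

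## 8. Polyhedral symmetry

Let $G\subset SO(3)$ be the rotation group of $V$. It is dihedral, tetrahedral, octahedral or icosahedral. Its inverse image in $U(2)$ consists of symmetries of $\mathcal C$, and acts transitively on $\mathcal C$. So $c$ is determined by its value at one point $x$.

The normal space at $x$ is the sum of the radial line and the complex line orthogonal to $x$. Each vertex has a non-trivial stabilizer in $G$, and the lift of this stabilizer which fixes $x$ rotates the complex line. The fixed subspace is therefore one-dimensional. By Proposition 4, $F$ is a multiple of $\nabla L$, with a coefficient depending continuously on $L$.

By Proposition 6 with $n=1$, the coefficient tends to
$$\frac{1-2L^2}{L(1-L^2)}.$$
For small $\varepsilon$ it is positive at $L_-$ and negative at $L_+$, so it vanishes in between. Propositions 5 and 7 now give:

**Theorem 1.** *Let $V$ be the set of vertices of a regular solid, or of a regular polygon with at least three sides. For every small $\varepsilon$ there is a five-dimensional stationary vacuum black hole, invariant under the binary rotation group of $V$, whose bifurcation surface consists of $|V|$ copies of $S^1\times S^2$. Its Killing fields are spanned by $T$ and $K$.*

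The analogous configuration for two antipodal points is a pair of rings in orthogonal planes. That solution is known explicitly [7], and has a second rotation.

## 9. Cyclic symmetry and helical rings

Let $\mathcal C$ be the helical curve through $x\in\Pi$. Complex conjugation on $\mathbf C^m$, combined with $t\mapsto-t$, is a symmetry fixing $x$. When $D$ is even, so is the reflection of the factor $\mathbf R$. The common fixed subspace in $N$ is $\mathbf R^m$. By Proposition 4, $F$ is a continuous vector field
$$F=(F_1,\dots,F_m):\Pi\to\mathbf R^m.$$

The first term of (9) vanishes on a whole hypersurface in $\Pi$. This is the degeneracy of the leading-order theory. We need not compute the corrections which lift it in the interior, because the cyclic groups control the boundary.

**Proposition 8.** *For small $\varepsilon$, $F$ points strictly into $\Pi$ along every face.*

*Proof:* Otherwise there is a sequence with $\varepsilon\to0$ on which this fails at one fixed face. Pass to a subsequence to which Proposition 6 applies.

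The components of $\nabla L$ are $w_j^2R_j/L$, and they tend to zero for $j\in J$. The second term of (9) lies in $\bigoplus_{j\in J}\mathbf C_j$. So the two terms are orthogonal, and
$$F\cdot\nabla L\longrightarrow\frac{1-(n+1)L^2}{L(1-L^2)}\,|\nabla L|^2.$$
This is positive on the face $L=L_-$ and negative on the face $L=L_+$.

On the face $R_j=\mu$ we have $j\in J$ and $\rho_j=1$. If $\gamma$ rotates $\mathbf C_j$ through the angle $\vartheta_j(\gamma)$, then
$$F_j\longrightarrow\frac{n(n+1)}2\sum_{\gamma\in\Gamma_J,\ \gamma\ne1}\frac{1-\cos\vartheta_j(\gamma)}{|\rho-\gamma\rho|^{n+2}}.$$
Every term is non-negative, and those with $\gamma\in C_{p_j}$ are positive. In each case the limit points strictly inwards, a contradiction. ∎

In the coordinates $R_1^2,\dots,R_m^2$, the set $\Pi$ is a compact convex polytope. By Brouwer's theorem, a continuous vector field on it which points inwards along every face has a zero. At that point $c=0$, and Propositions 5 and 7 give:

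**Theorem 2.** *Let $D\ge5$, let $m=\lfloor(D-1)/2\rfloor$, and let $p_1,\dots,p_m\ge3$ be pairwise coprime. Let $K$ be the rotation with weights $w_j=\prod_{i\ne j}p_i$. For every small $\varepsilon$ there is a $D$-dimensional, asymptotically flat, stationary vacuum black hole with a connected, non-degenerate horizon, generated by $T+K$, with bifurcation surface $S^1\times S^{D-3}$. Its Killing fields are spanned by $T$ and $K$. In particular, Reall's conjecture holds in every dimension $D\ge5$.*

The simplest example has $D=5$, with a horizon that follows a $(3,4)$ torus curve in $\mathbf C^2$. Its length is fixed by the balance between tension and rotation. At one end of the range of shapes three strands attract each other across a small triangle, at the other end four strands attract across a small square, and the equilibrium lies between them. The argument does not locate this shape, show that it is unique, or address its stability.
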